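# Mean-field behavior for polycubes in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study polycubes, or site animals, on $\mathbb Z^d$. We prove that in all sufficiently high dimensions the number of polycubes with $n$ cubes is asymptotic to $C_d\lambda_d^n n^{-5/2}$. We also prove that their radius of gyration is asymptotic to a constant times $n^{1/4}$, and that their scaling limit is integrated super-Brownian excursion. Such results were known for bond trees, through the work of Hara and Slade and of Derbez and Slade. We further give a formula for the number of polycubes whose relative error vanishes as $d\to\infty$, uniformly in $n$.

The proof consists of (a) a lace expansion along the minimal spanning tree of a polycube; (b) bounds on its coefficients, which are small because of a non-backtracking constraint; (c) a bootstrap argument; and (d) a cubic recursion, which converts generating-function estimates into asymptotics at fixed $n$.

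## 1. Introduction

### 1.1 Motivation

Polycubes are the $d$-dimensional version of polyominoes. Klarner [17] showed that their number has an exponential growth rate. The correction to this rate is predicted to be a power of the size, with exponent $-5/2$ above eight dimensions [19], and numerical work supports the prediction [16, 20]. To our knowledge, the exponent has not been determined in any dimension $d\ge2$.

The lace expansion of Brydges and Spencer [7] has been applied to branched polymers made of *bonds*, whose branches interact only when they intersect. In a polycube, branches also interact when they touch. We represent a polycube by its minimal spanning tree, which makes this contact interaction repulsive. A site has $2d$ neighbors, so a loop closed by a contact is about $2d$ times heavier than a loop closed by an intersection. The shortest such loop is a step followed by a contact along the same bond. It has weight of order one, and a diagrammatic bound that includes it has no small parameter.

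We overcome this by noting that a tree bond is not a contact. The effect resembles that of the non-backtracking lace expansion of Fitzner and van der Hofstad [11]: immediate reversals are kept out of the loops, so that a loop has at least four bonds. In [11] this improves numerical constants. Here it holds for the contact loops, and it is the reason that our bounds are summable. We also use a device from [11], which allocates each rib to only one line of a diagram.

### 1.2 The model

A *polycube* is a finite nonempty subset of $\mathbb Z^d$ that is connected by nearest-neighbor bonds. Its elements are called *cubes*. Let $A_d(n)$ be the number of polycubes with $n$ cubes, up to translation. Put $\lambda_d=\lim_n A_d(n)^{1/n}$ and $z_c=1/\lambda_d$. The *one-point* and *two-point functions* are
$$g=\sum_{P\ni0}z^{|P|},\qquad G(x)=\sum_{P\ni 0,x}z^{|P|},$$
where the sums run over polycubes. We usually omit $z$ from the notation.

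Choose one of the $A_d(n)$ polycubes uniformly, and let $X_0,X_1,\dots$ be independent uniform cubes of it. The *radius of gyration* $R_n$ is defined by $R_n^2=\frac12\mathbb E|X_1-X_0|^2$.

**Fourier transforms.** We write $\hat f(k)=\sum_xf(x)e^{\mathrm ik\cdot x}$ for $k\in[-\pi,\pi]^d$, and $\star$ for convolution on $\mathbb Z^d$. Integrals over $k$ use normalized Lebesgue measure. Let $\delta$ be the unit mass at the origin, and let $D(x)=\mathbf 1_{\{|x|=1\}}/(2d)$.

**The mean-field limit.** Consider the Brownian continuum random tree, normalized so that the distance between two points sampled from its mass measure has density $te^{-t^2/2}$. Let $U_0,U_1,\dots$ be independent such samples. Let $W$ be standard Brownian motion in $\mathbb R^d$ indexed by the tree. The image of the mass measure under $u\mapsto W_u-W_{U_0}$ is *integrated super-Brownian excursion* (ISE) [2].

### 1.3 Results

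There is a finite $d_0$ for which the following theorems hold.

**Theorem 1.1 (Infrared bound).** For $d\ge d_0$ and $0\le z<z_c$,
$$0\le\hat G(k)\le\frac{4}{d\,[1-\hat D(k)]}.$$

In particular, the square condition $G^{\star4}(0)<\infty$ holds at $z_c$. Our main result is the following.

**Theorem 1.2 (Number and size of polycubes).** For $d\ge d_0$ there are positive constants $V_d$ and $\sigma_d$, both equal to $1+O(d^{-1/2})$, such that as $n\to\infty$,
$$A_d(n)\sim\frac{\lambda_d^{\,n}\,n^{-5/2}}{2d\sqrt{2\pi V_d}},\qquad R_n^2\sim\sigma_d\sqrt{\frac{\pi n}{8V_d}}.$$

The next theorem requires no relation between size and dimension.

**Theorem 1.3 (Enumeration uniformly in the size).** As $d\to\infty$, uniformly in $n\ge1$,
$$A_d(n)=(1+o(1))\,\frac{n^{n-2}}{2d\;n!}\Big(\frac{\lambda_d}{e}\Big)^n .$$

**Theorem 1.4 (Scaling limit).** Let $d\ge d_0$ and $\kappa^2=\sigma_d/(d\sqrt{V_d})$. For every $r\ge1$, as $n\to\infty$,
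$$\Big(\frac{X_j-X_0}{\kappa\,n^{1/4}}\Big)_{j=1}^r\ \Longrightarrow\ \big(W_{U_j}-W_{U_0}\big)_{j=1}^r .$$

Equivalently, the rescaled empirical measure of the polycube, seen from $X_0$, converges in law to ISE. We do not compute $d_0$, and the proof does not reach the conjectured range $d>8$.

### 1.4 Relations to the literature

**Polycubes.** Madras proved that $A_d(n)\le C(d)\,n^{-(d-1)/d}\lambda_d^n$ [21] and that $A_d(n+1)/A_d(n)\to\lambda_d$ [22]. Barequet, Barequet and Rote [4] proved that $\lambda_d\sim2ed$ as $d\to\infty$. See [12] and its sequel for sharper bounds on $\lambda_d$.

**Bond models.** Hara and Slade proved the infrared bound for bond trees and bond animals [13], and the analogue of Theorem 1.2 for bond trees [14]. Derbez and Slade [8] obtained ISE for bond trees. The dimensions in [13] were made explicit in [11]. Recent work includes near-critical estimates [18] and an approach without the lace expansion [9]. None of these papers treats site animals.

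**Methods.** Selecting a spanning tree by a rule on the omitted bonds goes back to Penrose [24]. We use the inclusion–exclusion form of the lace expansion [23] and a bootstrap as in [25]. Comparing the derivative of the susceptibility with its cube originates in [6, 15]. The mean-field coefficients below are those of [5]. The identification of ISE uses Aldous's self-similarity [3], in the spirit of [1]. We pass to fixed $n$ by a real-variable argument, in place of the complex-analytic estimates of [8, 14].

## 2. Overview of the proof

### 2.1 Philosophy of the proof

We work with
$$p=2dg,\qquad S=\delta+2d\,D\star G,\qquad s=\hat S(0),\qquad \partial=z\,\frac{d}{dz}.$$
For a power series $f$, let $[f]_n$ be the coefficient of $(z/z_c)^n$. We write $f\preceq f'$ when this inequality holds coefficient by coefficient. Then $s_n:=[s]_n$ satisfies
$$s_0=1,\qquad s_n=2d\,n^2A_d(n)z_c^n,\qquad [p]_n=s_n/n\quad(n\ge1).$$
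The mean-field value of $s_n$ is
$$\bar s_n=\frac{n^ne^{-n}}{n!}\sim(2\pi n)^{-1/2},\qquad \bar s_0=1.$$
Constants $C$, and those implied by $O(\cdot)$, are absolute unless stated otherwise.

The proof has four parts. The first three give the infrared bound. The fourth supplies an approximate recursion $ns_n\approx[s^3]_n$, which replaces a relative error $\eta$ in the coefficients by $\eta^3$.

### 2.2 Part (a): The expansion

**Proposition 2.1 (Lace expansion).** There are power series $\Pi^{(N)}(x)$ with nonnegative coefficients such that $J=p\delta+\sum_{N\ge1}(-1)^N\Pi^{(N)}$ is invariant under the lattice symmetries and satisfies, as formal power series,
$$2d\,G=J\star S,\qquad S=\delta+D\star J\star S.\tag{2.1}$$

### 2.3 Part (b): Bounds on the coefficients

Let $f(z)=\sup_k[1-\hat D(k)]\,|\hat S(k)|$.

**Proposition 2.2 (Diagrammatic bounds).** If $d\ge29$, $z<z_c$, $p\le2$ and $f(z)\le5$, then
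$$\sum_x(1+|x|^2)\,\Pi^{(N)}(x)\le2\,(Cd^{-1/2})^N.$$

### 2.4 Part (c): The bootstrap

**Proposition 2.3 (Completion of the bootstrap).** For $d$ large and all $z<z_c$, we have $p\le3/2$, $f(z)\le4$, and
$$p=1-1/s+O(d^{-1/2}).\tag{2.2}$$

### 2.5 Part (d): The cubic recursion

**Proposition 2.4 (Three-arm estimate).** For $d$ large there is a power series $\Lambda_2\succeq0$ with $\Lambda_2(z_c)\le Cd^{-1/2}$ such that
$$0\preceq ps^3-\partial s\preceq6\Lambda_2\,ps^3.\tag{2.3}$$

Lemma 5.2 sharpens (2.3) so that the error becomes arbitrarily small in a fixed dimension.

**Organization of this paper.** Section 3 derives the expansion. Section 4 bounds it and completes the bootstrap. Section 5 treats three arms, and Section 6 proves the theorems.

## 3. The expansion

### 3.1 Minimal trees and arms

Order the bonds of $\mathbb Z^d$ lexicographically by their midpoints. This order is translation invariant. Each polycube has a unique minimal spanning tree. By the cycle rule, this is the spanning tree for which every omitted bond between two cubes exceeds all bonds on the tree path joining its ends. We call the trees that arise in this way *minimal trees*.

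**Definition 3.1 (Conflicts).** An *embedded tree* is a finite tree whose vertices have positions in $\mathbb Z^d$, with tree neighbors at neighboring positions. Two vertices at tree distance at least $2$ are *in conflict* if one of the following holds:

1. They have the same position.
2. Their positions are joined by a bond that does not exceed all bonds on the tree path between them.

An embedded tree is a minimal tree exactly when it has no conflict. Whether two vertices conflict depends only on the path between them, up to translation. Hence subtrees of minimal trees are minimal. Put
$$B(x)=\mathbf 1_{\{|x|\le1\}},\qquad\text{so that}\qquad B=\delta+2dD.$$
If vertices at $x$ and $y$ conflict, then $B(x-y)=1$. By parity, a conflict of the second kind closes a loop of at least four bonds.

**Definition 3.2 (Ribs and arms).**

1. A *rib* is a minimal tree containing $0$. A *link* is a pair $(e,R)$ of a unit vector and a rib.
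2. A *word* is a sequence $\alpha=((e_1,R_1),\dots,(e_\ell,R_\ell))$ of links. Its *length* is $\ell(\alpha)=\ell\ge0$, and its *size* $|\alpha|$ is the total number of vertices in its ribs.
3. Put $x_j=e_1+\dots+e_j$. The *end* of $\alpha$ is $x_\ell$. The tree of $\alpha$ consists of the translates $R_j+x_j$, with consecutive roots joined by a bond. The first step $e_1$ is not a bond of this tree.
4. An *arm* is a word whose tree has no conflict. The empty word is an arm, with end $0$.
5. The *depth* of a vertex of an arm is one plus its tree distance to $x_1$. The depth of a vertex of a rib is its tree distance to $0$.

Consecutive links of an arm again form an arm. Nonempty arms ending at $x$ correspond bijectively to pairs of a unit vector $e$ and a minimal tree containing $e$ and $x$. Therefore $S(x)$ is the generating function, by size, of the arms ending at $x$. Let $S_m(x)$ be the contribution of the arms of length $m$.

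**Lemma 3.3 (Cutting bounds).**

(i) Each $S_m$ is even, $S_0=\delta$, $S_1=pD$, and $S_{\ell+m}\preceq S_\ell\star S_m$. Consequently $S\preceq\delta+pD\star S$, and for $j\ge1$,
$$(1+m)^jS_m\preceq j!\sum_{m_0+\dots+m_j=m}S_{m_0}\star\dots\star S_{m_j}.\tag{3.1}$$

(ii) Ribs with a marked vertex of depth $m$ and position $y$ have generating function $\preceq gS_m(y)$.

(iii) Arms with a marked vertex of depth $m$ and position $y$ have generating function $\preceq mS_m(y)\,s$. If the marked vertex is in the last link, the bound is $mS_m(y)$.

*Proof.* (i) For $m\ge1$, $S_m$ is the convolution of $2dD$ with the generating function of minimal trees in which $0$ and $x$ are at tree distance $m-1$. The latter is even by translation invariance. Cutting a word gives submultiplicativity. Inequality (3.1) follows because $(1+m)^j\le j!\binom{m+j}{j}$.

(ii) The case $m=0$ is clear. Otherwise, cut the first bond on the path to the marked vertex. This leaves a rib and an arm of length $m$.

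(iii) Suppose that the mark is in the last link. Regarding it as the new end gives an arm of length $m$ ending at $y$. The old end is one of the $m$ roots of this arm, which gives the bound $mS_m(y)$. In general, first cut the word after the link containing the mark. The remaining links contribute at most $s$. ∎

### 3.2 Derivation of the expansion

Let $\gamma$ and $\gamma'$ be nonempty arms. We write $\gamma\to\gamma'$ if the concatenation $\gamma\gamma'$ is not an arm, but becomes one when its last link is removed.

**Lemma 3.4 (Inclusion–exclusion).** Let $\gamma$ be a nonempty arm, and let $F$ be a function on words that vanishes above some size. Then
$$\sum_{\xi:\ \gamma\xi\text{ arm}}F(\xi)=\sum_{N\ge0}(-1)^N\sum_{\gamma\to\gamma_1\to\dots\to\gamma_N}\ \sum_{\xi\text{ arm}}F(\gamma_1\cdots\gamma_N\xi).\tag{3.2}$$

*Proof.* If $\xi$ is an arm and $\gamma\xi$ is not, then $\xi$ has a unique initial segment $\gamma_1$ with $\gamma\to\gamma_1$. Hence the left side of (3.2) equals
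$$\sum_{\xi\text{ arm}}F(\xi)-\sum_{\gamma_1:\ \gamma\to\gamma_1}\ \sum_{\xi:\ \gamma_1\xi\text{ arm}}F(\gamma_1\xi).$$
The inner sum has the same form as the left side of (3.2), so we can iterate. The iteration ends because each $\gamma_i$ has positive size. ∎

*Proof of Proposition 2.1.* Let $\Pi^{(N)}(x)$ be the sum of $z^{|\gamma_0|+\dots+|\gamma_N|}$ over chains $\gamma_0\to\dots\to\gamma_N$ in which $\gamma_0$ is a single link and the ends of $\gamma_1,\dots,\gamma_N$ sum to $x$.

The series $2dG(x)$ counts the arms $\gamma_0\xi$ in which $\gamma_0$ is a single link and $\xi$ ends at $x$. Applying (3.2) to each power of $z$ gives $2dG=J\star S$. The second identity in (2.1) follows from the definition of $S$.

The functions $G$ and $S$ count polycubes, so they are invariant under the lattice symmetries. Since $J=2dG-J\star(S-\delta)$, the invariance of $J$ follows by induction on the power of $z$. ∎

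## 4. The diagrammatic bounds

### 4.1 Bounds on chains

Define
$$Q(x)=\sum_{m\ge1}(1+m)^4\,(S_m\star B)(x)\,\mathbf 1_{\{x\ne0\text{ or }m\ge2\}},\qquad \beta=\|S\star S\star Q\|_\infty .\tag{4.1}$$
The indicator is the non-backtracking constraint. The term that it removes is a multiple of $(S_1\star B)(0)=p$, which is close to $1$ at the critical point.

For a nonempty arm $\gamma$ and $N\ge1$, put
$$\psi_N(\gamma)=\sum_{\gamma\to\gamma_1\to\dots\to\gamma_N}\ \prod_{i=1}^Nz^{|\gamma_i|}\,(1+\ell(\gamma_i))^2.$$
Let $c_K=\hat S_K(0)$ be the total weight of the arms of length $K$.

**Lemma 4.1 (Bound on chains).** For $K,N\ge1$,
$$\sum_{\gamma\text{ arm},\ \ell(\gamma)=K}z^{|\gamma|}\,\psi_N(\gamma)\le p\,\beta^N\max_{i<K}c_i.\tag{4.2}$$

*Proof.* For a vertex $a$ of an arm $\gamma$, let $y_a$ be its position relative to the end of $\gamma$. We first prove that
$$\psi_N(\gamma)\le\beta^{N-1}\sum_{a\in\gamma}Q(y_a).\tag{4.3}$$

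Suppose that $\gamma\to\gamma'$. Then some vertex $a$ of $\gamma$ conflicts with a vertex $b$ in the last link of $\gamma'$. Let $m$ and $y$ be the depth and position of $b$ in $\gamma'$. Then $\ell(\gamma')\le m$ and $B(y-y_a)=1$.

If $y_a=0$, then $a$ is the last root of $\gamma$, because the vertices of $\gamma$ have distinct positions. In that case the tree distance from $a$ to $b$ is $m$, so $m\ge2$. We may therefore insert the indicator in (4.1). Lemma 3.3(iii) now gives (4.3) for $N=1$.

For the induction step, we bound $\psi_N(\gamma')$ by (4.3). This produces a further sum of $Q(y_{a'})$ over the vertices $a'$ of $\gamma'$. The path from the first root of $\gamma'$ to $a'$ leaves the path to $b$ at a vertex $u$, for which there are $m$ choices.

Cut off the branch at $u$ that leads to $a'$, taking it to be empty if $a'=u$. This branch is an arm from $u$ to $a'$. The path to $b$ contains all roots of $\gamma'$, so what remains is an arm with the same end and with $b$ in its last link. Summing over the branch gives at most $\|S\star Q\|_\infty\le\beta$. Summing over what remains gives at most $mS_m(y)$. Since $m^2(1+m)^2\le(1+m)^4$, this proves (4.3) for $N+1$.

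Finally, we sum (4.3) over the arms $\gamma$ of length $K$. If $a$ lies in link $i$, cut $\gamma$ immediately before and after that link. By Lemma 3.3(ii),
$$\sum_{\gamma}z^{|\gamma|}\sum_{a\in\gamma}Q(y_a)\le\sum_{i=1}^Kc_{i-1}\,p\,(S\star S_{K-i}\star Q)(0)\le p\,\beta\max_{i<K}c_i.\qquad∎$$

### 4.2 Bounds on simple diagrams

For $K\ge2$, define the loop diagram
$$\Lambda_K=\sum_{m+m'\ge K}(1+m)(1+m')\,(S_m\star S_{m'}\star B)(0).$$

**Lemma 4.2 (Loops are small).** Under the assumptions of Proposition 2.2, $\beta\le Cd^{-1/2}$ and $\Lambda_2\le Cd^{-1/2}$.

*Proof.* The integral $\int(1-\hat D)^{-14}$ is finite for $d\ge29$. It is nonincreasing in $d$ by Jensen's inequality: in dimension $d+1$, the function $1-\hat D$ is the average of its $d$-dimensional versions obtained by omitting one coordinate.

Pairing the steps of a closed walk gives $\int\hat D^{2j}\le(2j-1)!!\,(2d)^{-j}$. By Fourier inversion and the Cauchy–Schwarz inequality,
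$$\beta_0:=\|D^{\star2}\star S^{\star7}\star B\|_\infty\le5^7\int\frac{\hat D^2\,(1+2d|\hat D|)}{(1-\hat D)^7}\le Cd^{-1/2}.$$
Since $S\ge\delta$, the same bound holds with fewer factors of $S$.

By (3.1), $\Lambda_2$ is bounded by a diagram with four lines of total length at least $2$. Extracting two steps by Lemma 3.3(i) gives $\Lambda_2\le10p^2\beta_0$. In the same way, the terms with $m\ge2$ in $Q$ sum to at most $C\,D^{\star2}\star S^{\star5}\star B$. They therefore contribute at most $C\beta_0$ to $\beta$.

The term with $m=1$ is
$$Q_1(x)=16p\,(D\star B)(x)\,\mathbf 1_{\{x\ne0\}}.$$
For $x\ne0$ we have $(D\star B)(x)\le1/d$. Also $S\star S\le\delta+2pD\star S\star S$. Hence
$$\|S\star S\star Q_1\|_\infty\le32/d+C\beta_0.\qquad∎$$

*Proof of Proposition 2.2.* A chain that contributes to $\Pi^{(N)}(x)$ satisfies $1+|x|^2\le\prod_{i=1}^N(1+\ell(\gamma_i))^2$. Apply (4.2) with $K=1$, and then Lemma 4.2. ∎

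### 4.3 The bootstrap

*Proof of Proposition 2.3.* The functions $p$ and $f$ are continuous on $[0,z_c)$, and at $z=0$ they equal $0$ and $2$. It therefore suffices to show that the bounds $p\le2$ and $f\le5$ imply $p\le3/2$ and $f\le4$.

Assume the former bounds, and take $d$ large. By Proposition 2.2, the series in (2.1) converge absolutely, and
$$\sum_x(1+|x|^2)\,|J(x)-p\delta(x)|\le Cd^{-1/2}.\tag{4.4}$$
Thus $\hat S\,(1-\hat D\hat J)=1$. At $k=0$ this reads $\hat J(0)=1-1/s$. Together with (4.4), it gives (2.2) and $p\le3/2$.

If $p\le1/2$, then $s\le1/(1-p)\le2$ by Lemma 3.3(i), and so $f\le4$.

Suppose now that $p>1/2$. We have $1-\hat D(k)\ge2|k|^2/(\pi^2d)$. By the lattice symmetry of $J$ and (4.4),
$$|\hat J(0)-\hat J(k)|\le\frac{|k|^2}{2d}\sum_x|x|^2|J(x)|\le Cd^{-1/2}\,[1-\hat D(k)].$$
Consequently,
$$\frac1{\hat S(k)}=\frac1s+[1-\hat D(k)]\,\hat J(0)+\hat D(k)\,[\hat J(0)-\hat J(k)]\ge\frac{1-\hat D(k)}4 .$$
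Thus $f\le4$ in this case as well. ∎

From now on $d$ is large. By monotone convergence, the bounds on $p$, $\Pi^{(N)}$ and $\Lambda_2$ also hold at $z_c$.

## 5. Three arms

### 5.1 Stars

A *star* $\omega=(R,\alpha_0,\alpha_1,\alpha_2)$ consists of a rib and three arms. Its tree is formed by attaching each nonempty arm to the origin of $R$, using the first step of that arm. Its size is the total number of vertices. Let $\mathcal C_n$ be the set of stars of size $n$ without conflict.

Take a polycube with three marked cubes, not necessarily distinct. In its minimal tree, the paths between the marks meet at a unique vertex. Translate this vertex to $0$, and cut the first bond of each nontrivial path from $0$ to a mark. This gives a bijection between triply marked polycubes of size $n$, up to translation, and $\mathcal C_n$. Hence
$$2d\,z_c^n\,|\mathcal C_n|=ns_n.\tag{5.1}$$
The generating function of all stars is $gs^3$.

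**Lemma 5.1 (Long conflicts).** For $K\ge2$, the stars that contain a conflict between vertices at tree distance at least $K$ have generating function $\preceq6\Lambda_K\,gs^3$.

*Proof.* The two vertices lie in different pieces of the star, and there are six pairs of pieces. By Lemma 3.3, marking a vertex of depth $m$ and position $y$ multiplies the generating function of a piece by at most $(1+m)S_m(y)$.

Vertices of depths $m$ and $m'$ in different pieces are at tree distance $m+m'$. A conflict between them requires $B(y-y')=1$. Summing over the depths and positions gives $\Lambda_K$. ∎

Proposition 2.4 follows from (5.1), Lemma 5.1 with $K=2$, and Lemma 4.2.

### 5.2 Removing the interaction near the center

Fix $K\ge2$. A *prefix* $\rho$ consists of a rib $R$ and three chains
$$\gamma^i_0\to\gamma^i_1\to\dots\to\gamma^i_{N_i},\qquad i=0,1,2,\quad N_i\ge0,$$
such that each $\gamma_0^i$ has length $K$ and the star $(R,\gamma_0^0,\gamma_0^1,\gamma_0^2)$ has no conflict. Let $|\rho|$ be its total size, and put $\operatorname{sgn}\rho=(-1)^{N_0+N_1+N_2}$.

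For a triple $\xi=(\xi_0,\xi_1,\xi_2)$ of arms, let $\rho\xi$ consist of $R$ and the three words $\gamma_0^i\cdots\gamma^i_{N_i}\xi_i$. Define
$$\Theta_K=2d\sum_\rho\operatorname{sgn}(\rho)\,z^{|\rho|}.$$

**Lemma 5.2 (Factorization).** Uniformly in $K$,
$$2d\sum_\rho z_c^{|\rho|}\le1+Cd^{-1/2}.\tag{5.2}$$
Moreover, let $F$ be a function of a rib and three words, with $|F|\le1$. Then
$$2d\,z_c^n\,\Big|\sum_{\omega\in\mathcal C_n}F(\omega)-\sum_\rho\operatorname{sgn}(\rho)\sum_{|\xi|=n-|\rho|}F(\rho\xi)\Big|\le6[\Lambda_Kps^3]_n+3\sum_{\ell<K}[p^{\ell+1}s^2]_n.\tag{5.3}$$

*Proof.* Let $z<z_c$, and let $b_K$ be the sum over $N\ge1$ of the left side of (4.2). By Lemmas 4.1 and 4.2,
$$b_K\le Cd^{-1/2}\max_{i<K}c_i.$$
By (3.2), the arms of length at least $K$ have total weight at least $(c_K-b_K)s$. This weight is at most $s$, so $c_K\le1+b_K$.

Since $c_0=1$, induction on $K$ gives $c_K+b_K\le1+Cd^{-1/2}$. Hence $2d\sum_\rho z^{|\rho|}\le p\,(c_K+b_K)^3$. Using (2.2) and letting $z\uparrow z_c$ proves (5.2).

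For (5.3), apply (3.2) to each of the three arms. It shows that the double sum equals the sum of $F$ over the stars of size $n$ with two properties:

1. All three arms have length at least $K$.
2. There is no conflict when the arms are truncated to their first $K$ links.

A star in the symmetric difference of this set and $\mathcal C_n$ has either an arm shorter than $K$ or a conflict at tree distance at least $K$. The first case is bounded using $c_\ell\preceq p^\ell$, and the second by Lemma 5.1. ∎

## 6. Proof of the main results

### 6.1 The infrared bound and the susceptibility

*Proof of Theorem 1.1.* Summing over polycubes up to translation, we have
$$\hat G(k)=\sum_Pz^{|P|}\Big|\sum_{x\in P}e^{\mathrm ik\cdot x}\Big|^2\ge0.$$
The upper bound follows from $2d\hat G=\hat J\hat S$, since $|\hat J|\le2$ and $f\le4$. ∎

We next show that $s(z_c)=\infty$. By (2.3), $\partial s\preceq s^4$. The same inequality then holds for each partial sum $s^{(N)}$ of $s$. Integrating it gives, for $z\ge z_c$,
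$$s^{(N)}(z)^{-3}\ge s(z_c)^{-3}-3\log(z/z_c).$$
If $s(z_c)$ were finite, the series $s$ would therefore converge beyond $z_c$, which is impossible.

By (2.2) and (2.3), it follows that
$$p(z_c)=1+O(d^{-1/2}),\qquad \frac{\partial s}{s^3}=1-\frac1s+O(d^{-1/2}).\tag{6.1}$$
Integrating from $z_ce^{-\tau}$ to $z_c$ gives
$$s(z_ce^{-\tau})^{-2}=2\tau\,\big(1+O(\sqrt\tau)+O(d^{-1/2})\big).\tag{6.2}$$

### 6.2 A smoothing lemma

For $n_0+n_1+n_2=n$, put
$$\varrho_n(n_0,n_1,n_2)=\frac{\bar s_{n_0}\bar s_{n_1}\bar s_{n_2}}{n\bar s_n}.$$
Regard $n^2\varrho_n$ as a step function of $(x_0,x_1)=(n_0/n,n_1/n)$. It converges in $L^1$ to the Dirichlet probability density
$$\varrho(x)=\frac1{2\pi}(x_0x_1x_2)^{-1/2},\qquad x_2=1-x_0-x_1.\tag{6.3}$$
Indeed, Stirling's formula gives locally uniform convergence inside the simplex. The sums $\sum_m\bar s_m\bar s_{n-m}$ are bounded, so the terms with $\min_i n_i\le\varepsilon n$ contribute $O(\sqrt\varepsilon)+o(1)$.

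**Lemma 6.1 (Smoothing).** Let $n=n(j)\to\infty$. Let $a_m=a_m(j)\ge0$, with $a_m\le C\bar s_m$ for $m\le n$. Suppose that, for a bounded function $u$ and every $\tau>0$,
$$n^{-1/2}\sum_{m\ge0}a_me^{-\tau m/n}\to\int_0^\infty\frac{u(x)}{\sqrt{2\pi x}}\,e^{-\tau x}dx.\tag{6.4}$$

(i) The functions $u_j(x)=a_{\lfloor nx\rfloor}/\bar s_{\lfloor nx\rfloor}$ converge to $u$ weak-$*$ in $L^\infty[0,1]$.

(ii) Suppose also that $u\equiv1$, and that $|a_m/\bar s_m-1|\le\eta$ for $m_0\le m\le n$, with $m_0$ fixed. Then
$$\limsup_j\Big|\frac1{n\bar s_n}\sum_{n_0+n_1+n_2=n}a_{n_0}a_{n_1}a_{n_2}-1\Big|\le\eta^3.$$

*Proof.* The continuity theorem for Laplace transforms [10, Section XIII.1] states that convergence of the transforms of positive measures, for every $\tau>0$, implies vague convergence of the measures. Thus the measures with mass $n^{-1/2}a_m$ at $m/n$ converge vaguely to $(2\pi x)^{-1/2}u(x)\,dx$.

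By Stirling's formula, $u_j\to u$ when tested against continuous functions with compact support in $(0,1)$. These functions are dense in $L^1$, and the $u_j$ are bounded. This proves (i).

For (ii), write $a_m=\bar s_m(1+v_m)$ and expand the product against $\varrho_n$. The constant term tends to $1$. By symmetry, we may assume that a term with one or two factors of $v$ involves only $n_0$ and $n_1$.

Sums of product functions are dense in $L^1([0,1]^2)$. By (i), both $(u_j-1)\otimes1$ and $(u_j-1)\otimes(u_j-1)$ therefore tend to zero weak-$*$. These terms thus vanish in the limit, by (6.3). The term with three factors is at most $\eta^3+o(1)$ in absolute value. ∎

### 6.3 Uniform enumeration: proof of Theorem 1.3

We must show that $\sup_n|s_n/\bar s_n-1|\to0$ as $d\to\infty$.

**Fixed $n$.** There are $n^{n-2}(2d)^{n-1}$ embedded trees on the vertex set $\{1,\dots,n\}$, up to translation. Exactly $n!\,A_d(n)$ of them have no conflict. These include all embeddings whose bonds use distinct coordinate axes. Hence
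$$A_d(n)\le(2d)^{n-1}\,n^{n-2}/n!,$$
and for fixed $n$ the ratio of the two sides tends to $1$ as $d\to\infty$.

The inequality gives $2dz_c\ge1/e$. The asymptotics give $\limsup_d2dz_c\le1/e$, because $p(z_c)$ is bounded while $\sum_m m^{m-1}x^m/m!$ diverges for $x>1/e$. Thus $s_n\to\bar s_n$ for every fixed $n$. Since $\sum_{m\ge1}\bar s_m/m=1$ and $p(z_c)\to1$, it also follows that
$$\sum_{m\ge1}\big|[p]_m-\bar s_m/m\big|\to0.\tag{6.5}$$

**All $n$.** Fix $\eta\in(0,1)$. Suppose that along a sequence $d\to\infty$ there is an $n$ with $|s_n/\bar s_n-1|>\eta$, and take the least such $n=n(d)$. Then $n(d)\to\infty$, and $[s^3]_m\le Cn\bar s_n$ for $m<n$. Since $p$ has no constant term, (2.3) gives
$$\frac{s_n}{\bar s_n}=\sum_{m=1}^n[p]_m\,\frac{[s^3]_{n-m}}{n\bar s_n}+O(d^{-1/2}).$$

For fixed $m\ge1$, Lemma 6.1(ii) applies to $s$ with $n-m$ in place of $n$. Its hypothesis (6.4) holds with $u\equiv1$ by (6.2). Combining the lemma with (6.5), we obtain
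$$\limsup|s_n/\bar s_n-1|\le\eta^3<\eta,$$
a contradiction. ∎

### 6.4 Number and size: proof of Theorem 1.2

Fix $d$ large. By Theorem 1.3, $s_n/\bar s_n$ is uniformly close to $1$. Hence $[s^2]_n\le C$, and $[s^3]_m\le Cn\bar s_n$ for $m\le n$. For fixed $K$, the right side of (5.3) is therefore at most
$$(C\varepsilon_K+o(1))\,n\bar s_n,\qquad \varepsilon_K:=\Lambda_K(z_c).\tag{6.6}$$
Here $\varepsilon_K\to0$ as $K\to\infty$, because it is the tail of a convergent series. Taking $F=1$ in (5.3) gives
$$\limsup_n\frac{|ns_n-[\Theta_Ks^3]_n|}{n\bar s_n}\le C\varepsilon_K.\tag{6.7}$$

**The amplitude.** We have $\sum_n n\bar s_n(z/z_c)^n\le2\partial s\le Cs^3$, and $s\to\infty$ as $z\uparrow z_c$. Hence (6.7) implies
$$\limsup_{z\uparrow z_c}\big|\partial s/s^3-\Theta_K(z_c)\big|\le C\varepsilon_K.$$
The following two limits therefore exist and agree:
$$V=V_d:=\lim_{z\uparrow z_c}\partial s/s^3=\lim_{K\to\infty}\Theta_K(z_c).$$
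By (6.1), $V=1+O(d^{-1/2})$. Integration gives
$$s(z_ce^{-\tau})\sim(2V\tau)^{-1/2}\qquad(\tau\downarrow0).\tag{6.8}$$

**The coefficients.** Let
$$\eta=\limsup_n|\sqrt V\,s_n/\bar s_n-1|.$$
For large $d$ we have $\eta\le1/2$. By (6.8), Lemma 6.1(ii) applies to $\sqrt V s$ with any number larger than $\eta$. For each fixed $m$ it gives
$$\limsup_n\Big|\frac{V^{3/2}[s^3]_{n-m}}{n\bar s_n}-1\Big|\le\eta^3.$$

Insert this in (6.7), using (5.2) and dominated convergence, and then let $K\to\infty$. The result is
$$V\eta\le(1+Cd^{-1/2})\,\eta^3.$$
Thus $\eta\le2\eta^3\le\eta/2$, so $\eta=0$. We conclude that
$$s_n\sim(2\pi Vn)^{-1/2},\tag{6.9}$$
which is the stated formula for $A_d(n)$.

**The radius of gyration.** Put $\sigma=\sum_x|x|^2(D\star J)(x)$. By Proposition 2.2, $\sum_n|[\sigma]_n|<\infty$ and $\sigma_d:=\sigma(z_c)=1+O(d^{-1/2})$.

Taking second moments in (2.1) gives $\sum_x|x|^2S(x)=\sigma s^2$. By the definition of $S$, the $n$th coefficient of the left side is $(2R_n^2+1)s_n$ for $n\ge1$.

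By (6.9), $[s^2]_n\to1/(2V)$. Dominated convergence then gives $[\sigma s^2]_n\to\sigma_d/(2V)$. Dividing by $2s_n$ completes the proof. ∎

### 6.5 The scaling limit: proof of Theorem 1.4

Define the characteristic functions
$$\varphi_n(k_1,\dots,k_r)=\mathbb E\,e^{\mathrm i\sum_jk_j\cdot(X_j-X_0)/n^{1/4}},\qquad \varphi(k_1,\dots,k_r)=\mathbb E\,e^{\mathrm i\kappa\sum_jk_j\cdot(W_{U_j}-W_{U_0})},$$
and put $\varphi_0=1$. We show by induction on $r$ that $\varphi_n\to\varphi$.

**A recursion for the limit.** We use Aldous's decomposition [3]. The branch point of $U_0,U_1,U_2$ splits the continuum random tree into three subtrees, whose masses $(x_0,x_1,x_2)$ have density $\varrho$. Mark subtree $i$ at the branch point and at $U_i$. Rescale its mass by $x_i^{-1}$ and its distances by $x_i^{-1/2}$. The three marked trees are then independent of each other and of the masses. Each is a continuum random tree with two independently sampled points.

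Let $r\ge2$, and put $k_0=-(k_1+\dots+k_r)$. The decomposition gives
$$\varphi(k_1,\dots,k_r)=\int\varrho(x)\sum_{I_0,I_1,I_2}\prod_{i=0}^2x_i^{|I_i|}\,\varphi\big(x_i^{1/4}(k_i,k_{I_i})\big)\,dx.\tag{6.10}$$
The sum runs over the ways to distribute $\{3,\dots,r\}$ among three sets, and $k_I=(k_j)_{j\in I}$.

**A recursion for polycubes.** For a rib and three words with ends $y_0,y_1,y_2$, put
$$F_n=\prod_{i=0}^2e^{\mathrm ik_i\cdot y_i/n^{1/4}}\ \prod_{j=3}^r\Big(\frac1n\sum_ye^{\mathrm ik_j\cdot y/n^{1/4}}\Big).$$
Here $y$ runs over the positions of all vertices, with multiplicity. By the bijection in Section 5.1, $\varphi_n(k_1,\dots,k_r)$ is the average of $F_n$ over $\mathcal C_n$. We apply (5.3) to $F_n$, which is bounded by $1$ on configurations of size $n$.

Fix a prefix $\rho$, and let $m=|\rho|$. Removing $\rho$ from $\rho\xi$ deletes $m$ vertices and translates each arm by a bounded vector. This changes $F_n$ by $o(1)$, uniformly in $\xi$.

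A uniform arm of size $n_i\ge1$ is a uniform step followed by a uniform polycube with two independent uniform marks. Expand the second product in $F_n$ according to the arm that contains each vertex. By (6.9), the average of $F_n(\rho\xi)$ over $|\xi|=n-m$ equals $M_{n,m}+o(1)$, where
$$M_{n,m}=\sum_{n_0+n_1+n_2=n-m}\varrho_{n-m}(n_0,n_1,n_2)\sum_{I_0,I_1,I_2}\prod_{i=0}^2x_i^{|I_i|}\,\varphi_{n_i}\big(x_i^{1/4}(k_i,k_{I_i})\big),\qquad x_i=\frac{n_i}n.$$

Suppose that $M_{n,m}\to M$ for every fixed $m$. Divide (5.3) by $n\bar s_n$, and use (5.2), (6.6), (6.9) and dominated convergence. This gives
$$\limsup_n\big|V^{-1/2}\varphi_n(k_1,\dots,k_r)-\Theta_K(z_c)V^{-3/2}M\big|\le C\varepsilon_K.$$
Letting $K\to\infty$, we obtain $\varphi_n(k_1,\dots,k_r)\to M$. It remains to compute the limit of $M_{n,m}$.

**The case $r=1$.** Let $z=z_ce^{-\tau/n}$. By (2.1),
$$\frac1{\hat S(k/n^{1/4})}=\frac1s+\sum_x\big[1-\cos(k\cdot x/n^{1/4})\big](D\star J)(x).$$
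Using (6.8), Proposition 2.2 and dominated convergence, we find
$$\sqrt{V/n}\;\hat S(k/n^{1/4})\to\frac1{\sqrt{2\tau}+\kappa^2|k|^2/2}=\int_0^\infty\frac{\varphi(x^{1/4}k)}{\sqrt{2\pi x}}\,e^{-\tau x}dx.$$
The equality follows from
$$\varphi(x^{1/4}k)=\int_0^\infty\frac yx\,e^{-y^2/(2x)}e^{-\kappa^2|k|^2y/2}dy,\qquad \int_0^\infty\frac{y\,e^{-y^2/(2x)}}{\sqrt{2\pi x^3}}\,e^{-\tau x}dx=e^{-y\sqrt{2\tau}}.$$

For $\ell\ge1$, the $\ell$th coefficient of $\hat S(k/n^{1/4})$ is $s_\ell\,\hat D(k/n^{1/4})\,\varphi_\ell((\ell/n)^{1/4}k)$, which is real. Apply Lemma 6.1(i) to the nonnegative coefficients of $\sqrt V\,(s+\hat S(k/n^{1/4}))$, with $n-m$ in place of $n$. By (6.9), the step function of $\ell/(n-m)$ with values $\varphi_\ell((\ell/n)^{1/4}k)$ converges weak-$*$ to $\varphi(x^{1/4}k)$.

Now use the recursion with $(k_1,k_2)=(k,0)$. Only the factors with $i=0,1$ are nontrivial, and they are even in $k$. As in the proof of Lemma 6.1(ii), their tensor product converges weak-$*$. By (6.3) and (6.10), $M_{n,m}\to\varphi(k,0)=\varphi(k)$. Hence $\varphi_n(k)\to\varphi(k)$.

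**The induction step.** For $r\ge2$, every characteristic function in $M_{n,m}$ has at most $r-1$ arguments. By the induction hypothesis and Lévy's continuity theorem, these functions converge locally uniformly. By (6.3), $M_{n,m}$ therefore converges to the right side of (6.10). This proves that $\varphi_n\to\varphi$. ∎
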